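\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bj}{\mathbf j}
\newcommand{\tG}{\widetilde G}
\newcommand{\tK}{\widetilde K}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
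\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nrd}{Nrd}

\title{Normal Structure and the Congruence Subgroup Property\\ of Anisotropic Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an anisotropic simply connected group over a number field whose archimedean forms are groups $\SU(a,b)$, not all compact. We prove Serre's congruence subgroup conjecture for $G$ whenever the $S$-rank is at least $2$. This covers all cocompact lattices in $\SU(a,b)$ with $a,b\ge2$, and yields a standard classification of normal subgroups for groups that have no unipotent elements.
\end{abstract}

\section{Introduction}

A normal subgroup in the group of points of a simple group scheme is expected to lie between two congruence-type subgroups of the same level. For Chevalley groups this was shown by L.~Vaserstein and E.~Abe. A.~Stavrova and A.~Stepanov~\cite{SS} proved it for groups of isotropic rank at least $2$ with invertible structure constants, and L.~Danilevich~\cite{Dan} treated isotropic odd orthogonal groups with $2$ not invertible. Each of these proofs finds unipotent elements inside the given subgroup.

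An anisotropic group has no unipotent elements to find. Over a ring of $S$-integers, G.~Margulis~\cite{Mar} showed that noncentral normal subgroups have finite index if the $S$-rank is at least $2$. What remains is the congruence subgroup problem. J.-P.~Serre~\cite{Ser} conjectured that the congruence kernel of a simply connected simple group is finite in this situation, provided that the group is isotropic at the finite places of $S$.

The conjecture is known for isotropic groups, by work of M.\,S.~Raghunathan and many others. Starting from M.~Kneser's treatment of spinor groups, A.~Rapinchuk and G.~Tomanov proved it for anisotropic groups of all types except $\mathrm A_n$, $\mathrm D_4$ and $\mathrm E_6$. In type $\mathrm A_n$ these methods reach Hermitian forms in at least four variables over a field or a quaternion algebra; see the survey~\cite{PRs}. They need large semisimple subgroups, whereas the unitary group of a division algebra may have no proper semisimple subgroups at all.

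For arbitrary groups there are results with $S$ infinite. G.~Prasad and Rapinchuk~\cite{PR} treated sets $S$ containing a generalized arithmetic progression, and this hypothesis was weakened in~\cite{RT,Rap}. These theorems assume the Margulis--Platonov conjecture, whose proof was recently completed in~\cite{MP}.

Here we settle the conjecture, with $S$ finite, for the groups of type $\mathrm A_n$ that act on Hermitian symmetric domains. Let $G$ be an anisotropic absolutely almost simple simply connected group over a number field. Suppose that all its archimedean forms are groups $\SU(a,b)$ and that at least one is noncompact. Let $S$ be a finite set of places containing the archimedean ones and no finite place where $G$ is anisotropic. The main result (Theorem~\ref{main}) is that
\[\text{\emph{the congruence kernel $C^S(G)$ is trivial if $\mathrm{rk}_S\,G\ge2$.}}\]
The underlying division algebra may have any degree. By arithmeticity, this applies to every irreducible cocompact lattice in a product of groups $\SU(a_i,b_i)$ of total real rank at least $2$. So among irreducible higher rank lattices in Hermitian Lie groups, only types $\mathrm D_4$ and $\mathrm E_6$ are not covered by this theorem or by the results quoted above. We say nothing about totally definite groups, or about groups with a non-Hermitian archimedean form.

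The idea of the proof is to view a finite quotient of the arithmetic group as an \'etale cover of a Shimura variety and to reduce it modulo $p$. Along the way we obtain
\begin{itemize}
\item a Lefschetz theorem, which reduces questions on \'etale covers at Iwahori level to strata of dimension one (Proposition~\ref{lefschetz});
\item compatibility of an arbitrary \'etale cover with a Hecke correspondence at almost every completely split prime (Proposition~\ref{two-vertices});
\item an extension of any finite quotient to the group in which all these primes are inverted (Proposition~\ref{inverting}).
\end{itemize}
The theorems for infinite $S$ then finish the proof.

The link between covers modulo $p$ and $p$-arithmetic groups was found by Y.~Ihara for curves~\cite{Iha}. Reducing connectedness to one-dimensional strata is an idea of F.~Oort~\cite{Oor}, used at Iwahori level in~\cite{GY}. Our Hasse invariants are modelled on those of~\cite{Box,GK}, and the projective lines in Section~\ref{case-a} are Moret-Bailly pencils~\cite{MB}. The argument of Section~\ref{case-b} adapts the uniqueness of finite invariant sets of a correspondence~\cite{HP,Kri}. Disjoint divisors were used to build fibrations in~\cite{Tot}.

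\section{Basic Definitions}

\subsection{Unitary Groups}
Let $F$ be a totally real number field and $L$ a totally imaginary quadratic extension. Let $D$ be a central simple $L$-algebra of degree $n\ge2$, with an involution $\dagger$ inducing complex conjugation on $L$. Put
\[G=\SU(D,\dagger)=\{g\in D\mid g^\dagger g=1,\ \Nrd g=1\}.\]
Every group described in the introduction has this form (for $n=2$ the field $L$ is auxiliary). We always assume that $G$ is anisotropic over $F$ and that $G(F\otimes\R)$ is noncompact. By strong approximation~\cite[Theorem~7.12]{PlR}, $G(F)$ is dense in $G(\A_{F,f})$.

Let $\tG$ be the $\Q$-group of those $g\in D^\times$ for which $g^\dagger g$ is a rational scalar. Fix a maximal order of $D$ and a neat principal congruence subgroup $\tK=\prod_\ell\tK_\ell$ of $\tG(\A_f)$ with respect to it. Then $\tK\cap G(\A_{F,f})$ is a product $\prod_vK_v$. If $g\in\tG(\Q)$ lies in a neat compact open subgroup, then $g^\dagger g$ and $\Nrd g$ are roots of unity, hence trivial. Thus $g\in G(F)$.

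For a set $T$ of places of $F$ containing the set $\infty$ of archimedean places, put
\[\Gamma_T=\{g\in G(F)\mid g\in K_v\text{ for all }v\notin T\},\qquad \Delta=\Gamma_\infty .\]

\subsection{Congruence Kernel}
The congruence kernel $C^T(G)$ is the kernel of the map from the profinite completion of $\Gamma_T$ to $\prod_{v\notin T}K_v$. It is trivial if and only if every subgroup of finite index in $\Gamma_T$ contains $\Gamma_T\cap U$ for an open subgroup $U$ of this product.

Call $T$ \emph{admissible} if it contains $\infty$ and $G$ is isotropic over $F_v$ for all finite $v\in T$. For finite $T$ put $\mathrm{rk}_T\,G=\sum_{v\in T}\mathrm{rk}_{F_v}G$. We use the following known result.

\begin{proposition}\label{large}
Let $T$ be admissible. Suppose that $T$ contains all places above $p$, for all but finitely many primes $p$ that split completely in $L$. Then $C^T(G)=1$.
\end{proposition}

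Indeed, the places of $F$ that split completely in the Galois closure of $L/\Q$ form a generalized arithmetic progression with trivial Frobenius class. The set $T$ contains this progression up to a subset of Dirichlet density zero. For such admissible sets, \cite[Theorem~1.5]{RT} states that $C^T(G)=1$ if the Margulis--Platonov conjecture holds for $G$; see also~\cite{PR,Rap}. That conjecture says that every noncentral normal subgroup of $G(F)$ is the preimage of an open normal subgroup of the product of the compact groups $G(F_v)$, $v$ finite. It is classical for $n=2$ and for $D=\mathrm M_n(L)$~\cite[Chapter~9]{PlR}, and is proved in general in the preprint~\cite{MP}. This is the only place where we use it.

\subsection{\'Etale Covers}
Let $k=\overline{\mathbb F}_p$ and let $O$ be its ring of Witt vectors. Identify an algebraic closure of $O[1/p]$ with $\CC$. A \emph{cover} is a finite \'etale morphism. We recall from~\cite[Exp.~X and~XI]{SGA}:
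\begin{itemize}
\item[(E1)] Covers of a proper $O$-scheme are equivalent to covers of its reduced special fibre.
\item[(E2)] For a smooth proper $O$-scheme, restriction of covers to the fibre over $\CC$ is fully faithful. Its image contains every torsor under a finite group of order prime to $p$.
\item[(E3)] Every cover of a $\PP^1$-bundle is pulled back from the base.
\end{itemize}
A section of a cover is the same as an open and closed subset of degree one. Hence sections over two closed subsets glue if they agree at the points of the intersection.

\section{Shimura Varieties Modulo $p$}

\subsection{Integral Models}\label{models}
Choose $\beta=-\beta^\dagger$ in $D^\times$ such that the involution $x\mapsto\beta x^\dagger\beta^{-1}$ is positive. The $D^{\mathrm{op}}$-module $D$ with the alternating form $\mathrm{Tr}_{L/\Q}\mathrm{Trd}(\beta x^\dagger y)$ defines a PEL datum with group $\tG$~\cite[\S\S4--5]{Kot}. Its signature consists of integers $a_\tau$, indexed by embeddings $\tau\colon L\to\CC$, such that $a_\tau+a_{\bar\tau}=n$ and the real form of $G$ at $\tau|_F$ is $\SU(a_\tau,n-a_\tau)$. Fix a CM type $\Psi$ with $a_\tau\le n/2$ for $\tau\in\Psi$. Thus $a_\tau$ is the real rank at $\tau$. Let $\fD$ be the symmetric domain of $G(F\otimes\R)$.

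Call a prime $p>2n+1$ \emph{good} if it splits completely in $L$, the PEL datum is unramified at $p$, and $\tK_p$ is the stabilizer of a self-dual lattice. Almost all completely split primes are good. Fix a good $p$. Every $\tau$ is now an embedding $L\to\Q_p$, so $\Psi$ is in bijection with the places of $F$ above $p$, and
\[\tG(\Q_p)=\Q_p^\times\times\prod_{\tau\in\Psi}\GL_n(\Q_p),\qquad \tK_p=\Z_p^\times\times\prod_{\tau\in\Psi}\GL_n(\Z_p).\]
By changing the identification with $\CC$, we can match a given $\tau$ with any given place above $p$.

Let $\cX$ be Kottwitz's moduli scheme over $O$. It classifies abelian schemes $A$ up to prime-to-$p$ isogeny, with an action of $D^{\mathrm{op}}$ integral at $p$ and of the given signature, a prime-to-$p$ polarization, and a $\tK^p$-level structure. It is smooth, and $\cX_\CC$ is a finite union of copies of the Shimura variety of level $\tK$~\cite[\S\S5,~8]{Kot}. This variety is compact, as $G$ is anisotropic. The boundary of a toroidal compactification of $\cX$ is a relative divisor, so it is empty. Hence $\cX$ is projective and its Hodge line bundle is ample~\cite[Theorems~6.4.1.1 and~7.2.4.1]{Lan}. The \emph{neutral component} $\cX^\circ$ is the one with $\cX^\circ_\CC=\Delta\backslash\fD$.

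The $p$-divisible group of $A$ decomposes as
\[A[p^\infty]=\prod_{\tau\in\Psi}(H_\tau\times H_\tau^\vee)^n ,\]
where $H_\tau$ has height $n$ and, in characteristic $p$, dimension $a_\tau$. Quasi-isogenies $H_\tau\to H'_\tau$, together with their inverse duals, define a $p$-power quasi-isogeny $A\to A'$. All structures carry over to $A'$, so we get a new point of $\cX$. We say that it is obtained by \emph{replacing} $H_\tau$ with $H'_\tau$.

Let $\cY$ be the projective $\cX$-scheme classifying chains of isogenies of degree $p$
\[H_\tau=H_{\tau,0}\to H_{\tau,1}\to\dots\to H_{\tau,n}=H_\tau/H_\tau[p]\qquad(\tau\in\Psi).\]
This is the model of Iwahori level~\cite[Chapter~6]{RZ}. Extend the chains to all $i\in\Z$ by $H_{\tau,i+n}=H_{\tau,i}/H_{\tau,i}[p]$. For $\bj\in\Z^\Psi$, replacing each $H_\tau$ with $H_{\tau,j_\tau}$ gives a morphism $\pi_\bj\colon\cY\to\cX$. Write $\pi=\pi_0$.

Over $\CC$ the Tate modules of the $H_{\tau,i}$ form lattice chains. The scheme $\cY_\CC$ has a component $\Delta_I\backslash\fD$, where $\Delta_I\le\Delta$ is the stabilizer of the standard chains. On it $\pi_\bj$ is the natural projection onto a component $\Delta_\bj\backslash\fD$ of $\cX_\CC$. The group $\Delta_\bj$ is defined like $\Delta$, with the stabilizers of the $j_\tau$-th lattices at the places above $p$.

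\subsection{Stratification}
Let $X$ and $Y$ be the reduced special fibres of $\cX$ and $\cY$. At a geometric point of $Y$, the contravariant Dieudonn\'e modules $M_{\tau,i}$ of the $H_{\tau,i}$ are lattices in one isocrystal, with Frobenius $\Phi$. They satisfy
\[M_{\tau,i}\supset M_{\tau,i+1},\qquad M_{\tau,i+n}=pM_{\tau,i}\subset\Phi M_{\tau,i}\subset M_{\tau,i},\]
and the last inclusion has colength $a_\tau$.

Let $w_\tau$ be the relative position of the chains $(M_{\tau,i})_i$ and $(\Phi M_{\tau,i-a_\tau})_i$. It lies in the affine Weyl group of $\SL_n$, whose simple reflections are $s_r$, $r\in\Z/n$. Thus $w_\tau=1$ if the chains coincide, and $w_\tau=s_r$ if they differ exactly for $i\equiv r$. If $a_\tau=0$, then $w_\tau=1$ everywhere.

The level sets $Y_w$ of $w=(w_\tau)$ are the Kottwitz--Rapoport strata. (The usual definition uses $p\Phi^{-1}$ in place of $\Phi$, which relabels the strata and preserves lengths.) By the theory of local models~\cite[Chapters~3 and~6]{RZ}, \cite[\S\S6,~8]{Hai}, the stratified scheme $Y$ is \'etale locally a closed union of Schubert cells in a product of affine flag varieties. We use these consequences.
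\begin{itemize}
\item Each nonempty $Y_w$ is smooth of pure dimension $\ell(w)=\sum_\tau\ell(w_\tau)$. Its boundary lies in strata of smaller length. In particular, the locus $Z$ where all $w_\tau=1$ is finite.
\item Let $a_\tau>0$. The locus $C_{\tau,r}$, where $w_\tau\in\{1,s_r\}$ and the other $w_\sigma$ are trivial, is a smooth projective curve.
\item Let $\tau\ne\tau'$ and $a_\tau,a_{\tau'}>0$. The locus where $w_\tau,w_{\tau'}\in\{1,s_0\}$ and the other $w_\sigma$ are trivial is a smooth projective surface.
\end{itemize}
These curves and surfaces have pure dimension but need not be connected.

Replacing $H_\tau$ with $H_\tau^{(p)}$ along the Frobenius isogeny defines a $k$-morphism $\Fr_\tau\colon X\to X$. The same operation on the whole chain defines $\Fr_\tau\colon Y\to Y$. It replaces $M_{\tau,i}$ with $\Phi M_{\tau,i}$, so it is bijective on geometric points and preserves the strata.

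\section{Reduction to Curves}

\subsection{Hodge Classes}
Fix $\tau$ and omit it from the notation. Let $\cM_i$ be the de Rham bundle of $H_i$ on $Y$; its fibres are $M_i/pM_i$. It contains the Hodge subbundle $\omega_{H_i}$ and the image $\cC_i$ of Frobenius, with fibres $\Phi M_i/pM_i$. We have
\[\cC_i\cong(\cM_i/\omega_{H_i})^{(p)},\qquad \cM_i/\cC_i\cong\omega_{H_i}^{(p)}.\]
The cokernel $\cL_i$ of $\cM_{i+1}\to\cM_i$ is a line bundle.

Let $\omega_i$ and $\lambda_i$ be the classes of $\det\omega_{H_i}$ and $\cL_i$ modulo numerical equivalence, with rational coefficients. They depend only on $i$ modulo $n$. The isomorphisms above give $(\det\cM_i)^{p}\cong\det\cM_i$. Hence $\det\cM_i$ has class $0$, and $\det\cC_i$ has class $-p\omega_i$.

\begin{lemma}\label{degrees}
$(p-1)\lambda_i=p(\omega_{i+1}-\omega_i)$.
\end{lemma}
\begin{proof}
We compare degrees on a connected smooth projective curve mapping to $Y$. Let $N=\Ker(H_i\to H_{i+1})$.

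Suppose that $N$ is generically \'etale. Then the Frobenius $\cL_i^{(p)}\to\cL_i$ and the map $\cM_{i+1}/\cC_{i+1}\to\cM_i/\cC_i$ are generically bijective. Both have cokernel $\cM_i/(\cC_i+\mathrm{Im}\,\cM_{i+1})$. So $(1-p)\lambda_i$ and $p\omega_i-p\omega_{i+1}$ have the same degree.

Otherwise $N$ is killed by Frobenius generically, hence everywhere. The Frobenius of $H_i$ then factors through $H_{i+1}$, which gives a map $\cM_i^{(p)}\to\cM_{i+1}$. Its cokernel $\cB$ is a vector bundle with fibres $M_{i+1}/\Phi M_i$. The sequences
\[0\to\cB\to\cM_i/\cC_i\to\cL_i\to0,\qquad 0\to\cL_i^{(p)}\to\cM_{i+1}/\cC_{i+1}\to\cB\to0\]
are exact on fibres. So $p\omega_i-\lambda_i$ and $p\omega_{i+1}-p\lambda_i$ have the same degree.
\end{proof}

\begin{lemma}\label{ample}
Let $c_{\tau,i}$, for $\tau\in\Psi$ and $0\le i<n$, be positive rational numbers with $\sum_ic_{\tau,i}$ independent of $\tau$. Then $\sum c_{\tau,i}\,\omega_{\tau,i}$ is ample on $Y$.
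\end{lemma}
\begin{proof}
Normalize so that $\sum_ic_{\tau,i}=1$, and let $\bj$ range over $\{0,\dots,n-1\}^\Psi$. Then
\[\sum_{\tau,i}c_{\tau,i}\,\omega_{\tau,i}=\sum_\bj\Bigl(\prod_\tau c_{\tau,j_\tau}\Bigr)\sum_\tau\omega_{\tau,j_\tau}.\]
The pullback of the Hodge class of $X$ by $\pi_\bj$ is $2n\sum_\tau\omega_{\tau,j_\tau}$. So it is enough to show that the proper morphism $(\pi_\bj)_\bj\colon Y\to\prod_\bj X$ has finite fibres.

A point of a fibre is determined by quasi-isogenies $A_0\to A_\bj$ between given abelian varieties. These respect polarizations and level structures, and have bounded denominators at $p$. By positivity of the Rosati involution there are finitely many of them.
\end{proof}

\subsection{Hasse Invariants}\label{hasse}
The images of the $\cM_j$ for $i\le j\le i+n$ form a complete flag in $\cM_i$, with graded pieces $\cL_i,\dots,\cL_{i+n-1}$. At a geometric point, let $J_i\subset[i,i+n)$ be the set of indices where the induced filtration of $\cC_i$ jumps. In a basis adapted to both lattice chains one sees that $w_\tau$ and the family $(J_i)$ determine each other.

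Let $T$ be a reduced variety mapping to $Y$, such that $w_\tau$ is constant on a dense open subset. Let $J_i$ be the corresponding sets. On all of $T$ the subbundle $\cC_i$ lies in the Schubert variety of $J_i$. So its extreme Pl\"ucker coordinate is a map
\[h_{\tau,i}\colon\det\cC_i\to\bigotimes_{j\in J_i}\cL_j ,\]
which is nonzero exactly where the jump set equals $J_i$. By Lemma~\ref{degrees}, it is a section of a line bundle of class
\begin{equation}\label{class}
p\Bigl(\omega_i+\frac1{p-1}\sum_{j\in J_i}(\omega_{j+1}-\omega_j)\Bigr).
\end{equation}
The product $h_\tau=\prod_{0\le i<n}h_{\tau,i}$ is nonzero exactly where $w_\tau$ takes its generic value. All of this also holds over any algebraically closed extension of $k$.

\begin{lemma}\label{zero}
If $w_\tau$ is constant on an irreducible projective curve mapping to $Y$, then all $\omega_{\tau,i}$ have degree zero on this curve.
\end{lemma}
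\begin{proof}
The classes~\eqref{class} have degree zero. So $\mu=\max_i|\deg\omega_i|$ satisfies $\mu\le2n\mu/(p-1)$, and $p>2n+1$.
\end{proof}

\begin{lemma}\label{affine}
In its closure, each stratum $Y_w$ is the nonvanishing locus of a section of an ample line bundle.
\end{lemma}
\begin{proof}
Take the section $\prod_\tau h_\tau$. Let $m_{\tau,j}\in[0,n]$ count the $i\in[0,n)$ for which $J_{\tau,i}$ contains an index congruent to $j$ modulo $n$. By~\eqref{class}, the line bundle has class $p\sum c_{\tau,i}\,\omega_{\tau,i}$, where
\[c_{\tau,i}=1+\frac{m_{\tau,i-1}-m_{\tau,i}}{p-1}.\]
These numbers are positive and $\sum_ic_{\tau,i}=n$. Apply Lemma~\ref{ample}.
\end{proof}

\subsection{Extending Sections}
Let $Y^{\le d}$ be the union of the strata of dimension at most $d$. It is closed, and $Y^{\le1}$ is the union of the curves $C_{\tau,r}$.

\begin{proposition}\label{lefschetz}
\begin{itemize}
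\item[a.] Every connected component of a closed union of strata meets $Z$.
\item[b.] Let $W\to Y$ be a cover. Every section of $W$ over $Y^{\le1}$ extends to $Y$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Intersect the component with a stratum of least dimension that it meets. The intersection is a union of components of this stratum. It is projective, and it is affine by Lemma~\ref{affine}. So the stratum has dimension zero.

(b) Let $W^{\le d}$ be the preimage of $Y^{\le d}$, and let $d\ge2$. The complement of $W^{\le d-1}$ in $W^{\le d}$ is a disjoint union of smooth irreducible varieties $U$ of dimension $d$. By Lemma~\ref{affine}, the preimage of $\overline U\setminus U$ in the normalization of $\overline U$ is the support of an effective ample divisor. Hence $\overline U\setminus U$ is nonempty and connected~\cite[III.7.9]{Har}.

It follows that $\pi_0(W^{\le d-1})\to\pi_0(W^{\le d})$ is bijective. Therefore the given section is the trace of an open and closed subset of $W$. By (a), this subset has degree one over every component of $Y$.
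\end{proof}

\section{Covers and Isogenies}
From now on $S$ is a finite admissible set with $\mathrm{rk}_S\,G\ge2$, and $\rho\colon\Gamma_S\to Q$ is a homomorphism to a finite group. The rank condition allows us to fix $\tau\in\Psi$ such that one of the following holds, where $a=a_\tau$:
\begin{itemize}
\item[(A)] $2\le a\le n-2$;
\item[(B)] $a=1$, and $S$ contains a finite place $\fq$;
\item[(C)] $a=1$, and $a_{\tau'}=1$ for some $\tau'\in\Psi\setminus\{\tau\}$.
\end{itemize}

Let $p$ be a good prime that does not divide $|Q|$ and does not lie below a place of $S$. The restriction $\rho|_\Delta$ defines a $Q$-torsor on $\Delta\backslash\fD$. By (E2) it extends to $\cX^\circ$. Taking the trivial torsor on the other components, we get a $Q$-torsor $P$ on $\cX$.

Let $\pi'\colon\cY\to\cX$ replace $H_\tau$ with $H_{\tau,-a}$ and leave the other $H_\sigma$ alone. Put
\[f=\Fr_\tau\circ\pi'\colon Y\to X,\qquad W=\underline{\mathrm{Isom}}_Q(\pi^*P,f^*P).\]
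Our aim is to find a section of the cover $W\to Y$.

We again omit $\tau$ from $H_{\tau,i}$ and $M_{\tau,i}$. The map $f$ replaces the lattice $M_0$ with $\Phi M_{-a}$. Hence $f=\pi$ on $Z$ and on every curve $C_{\sigma,r}$ other than
\[C=C_{\tau,0}.\]
Over the union of these other curves, $W$ has the \emph{identity section}. This union meets $C$ in $Z$. In each of the three cases we prove:
\begin{equation}\label{goal}\tag{$*$}
\text{the identity section over $Z$ extends to a section of $W$ over $C$.}
\end{equation}

\subsection{A Real Place of Higher Rank}\label{case-a}
\begin{lemma}\label{lemma-a}
Statement~\eqref{goal} holds in case {\rm(A)}.
\end{lemma}
\begin{proof}
On $C$ we have $\Phi M_{i-a}=M_i$ for $i\not\equiv0\pmod n$. Since $C$ is reduced, the isogeny $H_{i-a}\to H_i$ is then the Frobenius over all of $C$. As $2\le a\le n-2$,
\[\Phi M_{-1}=M_{a-1}\subset M_1,\qquad p\Phi^{-1}M_{-1}=M_{n-a-1}\subset M_1 .\]
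So the group scheme $N=\Ker(H_{-1}\to H_1)$ over $C$ is killed by Frobenius and Verschiebung. It is therefore the Frobenius kernel of the vector group $\Lie N$, of rank $2$. Its subgroups $N'$ of order $p$ are parameterized by the $\PP^1$-bundle $\PP$ of lines in $\Lie N$. Replacing $H_\tau$ with $H_{-1}/N'$ gives a morphism $g\colon\PP\to X$.

The bundle $\PP\to C$ has two sections, given by the kernels of
\[H_{-1}\to H_0\qquad\text{and}\qquad H_{-1}=H_{-1-a}^{(p)}\to H_{-a}^{(p)} .\]
The second kernel lies in $N$ because $H_1=H_{1-a}^{(p)}$. The compositions of these sections with $g$ are $\pi$ and $f$, and the sections coincide over $Z$. By (E3), $g^*P$ is the pullback of a torsor on $C$. This identifies $\pi^*P$ with $f^*P$ over $C$, by the identity map over $Z$.
\end{proof}

\subsection{Endomorphisms}
Let $a=1$. A one-dimensional $p$-divisible group over a field has only one connected subgroup of order $p$, the Frobenius kernel. If $w_\tau=1$, all the isogenies $H_i\to H_{i+1}$ are Frobenius maps, so $H_\tau$ is connected. If $w_\tau=s_0$, exactly one isogeny in each period is \'etale, so the \'etale quotient of $H_\tau$ has height one.

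\begin{lemma}\label{rigid}
Let $a=1$, and let $x$ be a geometric point of $Y$ with $w_\tau(x)=s_0$. Suppose that the closure of its image contains a point $z$ with $w_\tau(z)=1$. Then the algebra $\mathcal E$ of $D^{\mathrm{op}}$-linear quasi-endomorphisms of $A_x$ equals $L$.
\end{lemma}
\begin{proof}
By specialization, $\mathcal E$ embeds in the corresponding algebra of $A_z$. Since $\End(A_z)\otimes\Z_p$ embeds in $\End(A_z[p^\infty])$, the algebra $\mathcal E_\tau=\mathcal E\otimes_{L,\tau}\Q_p$ embeds in $\End(H_{\tau,z})\otimes\Q$. The latter is a division algebra, because $H_{\tau,z}$ is connected of dimension one. So $\mathcal E_\tau$ is a division algebra too. Its action on the \'etale quotient of $H_{\tau,x}$ is a homomorphism $\mathcal E_\tau\to\Q_p$. Hence $\mathcal E_\tau=\Q_p$, that is, $\dim_L\mathcal E=1$.
\end{proof}

We will also use that numerically trivial line bundles on a projective variety over $k=\overline{\mathbb F}_p$ are torsion, and that all elements of $\GL_d(k)$ have finite order.

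\subsection{A Finite Place}\label{case-b}
\begin{lemma}\label{lemma-b}
Statement~\eqref{goal} holds in case {\rm(B)}.
\end{lemma}
\begin{proof}
Each component of $C$ meets $Z$, so $\pi$ and $f$ send it to the same component of $X$. Since $P$ is trivial outside $\cX^\circ$, we only have to treat $C^\circ=C\cap\pi^{-1}(\cX^\circ)$.

Put $V=W|_{C^\circ}$. The preimage of $Z$ in $V$ is $Z_1\sqcup Z_2$, where $Z_1$ is the identity section. Let $V^\flat$ be the union of the components of $V$ that meet both $Z_1$ and $Z_2$. If $V^\flat$ is empty, the components meeting $Z_1$ form the required section. Suppose that it is not empty.

\emph{A correspondence.} The group $\Gamma_S$ is dense in $G(F_\fq)$, and $G$ is isotropic at $\fq$. So some $\gamma\in\Gamma_S$ has unbounded powers in $G(F_\fq)$. Let $\cX_1$, $\cY_1$, $C_1^\circ$ be the analogues of $\cX$, $\cY$, $C^\circ$ at level $\tK\cap\gamma\tK\gamma^{-1}$. Note that $\gamma$ lies in $\tK_p$ at $p$. There are two covers $u,v\colon\cX_1\to\cX$: the first forgets part of the level structure, and the second translates it by $\gamma$. They lift to $\cY_1\to\cY$, do not change the chains $H_{\sigma,i}$, and commute with $\pi$ and $f$.

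Over $\CC$, on neutral components, $u$ and $v$ are induced by the maps $1$ and $\gamma^{-1}$ of $\fD$. Since $\rho$ is defined on $\gamma$, we get $u^*P\cong v^*P$ on $\cX^\circ_{1,\CC}$, and by (E2) on $\cX_1^\circ$. Both $\pi$ and $f$ map $C_1^\circ$ to $\cX_1^\circ$. Pulling back along them, we identify $u^*W$ and $v^*W$ over $C_1^\circ$, compatibly with the identity sections. Call this curve $V_1$. We have obtained covers $u,v\colon V_1\to V$ with $u^{-1}Z_i=v^{-1}Z_i$ for $i=1,2$. In particular, $u^{-1}V^\flat=v^{-1}V^\flat$.

\emph{An invariant function.} On each component of $V^\flat$, let $r$ be the number of points of $Z_1$ divided by the number of points of $Z_2$. Then $r\circ u=r\circ v$. The $\Q$-divisor $Z_1-rZ_2$ has degree zero on each component. So a positive multiple of it is the divisor of a rational function $\varphi$ on $V^\flat$, which is nonconstant on each component. The functions $u^*\varphi$ and $v^*\varphi$ have the same divisor, so their ratio is locally constant with values in $k^\times$. After replacing $\varphi$ by a power, $u^*\varphi=v^*\varphi$.

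\emph{The contradiction.} Let $y_0$ be a geometric generic point of a component of $V^\flat$, and $x_0\in C^\circ$ its image. Choose a full prime-to-$p$ level structure $\eta$ on $A_{x_0}$ that defines a point of the neutral component at every level. Since $\gamma\in G(F)\cap\tK_p$, every $\eta\gamma^j$ has the same property. Let $x_j\in C^\circ$ be $x_0$ with its level structure changed to $\eta\gamma^j\tK^p$.

Then $x_j$ and $x_{j+1}$ are the images under $u$ and $v$ of one point of $C_1^\circ$. Lifting successively, we find points $y_j\in V^\flat$ above $x_j$ with $\varphi(y_j)=\varphi(y_0)$. The fibres of $\varphi$ are finite, so $x_j=x_{j'}$ for some $j\ne j'$. Thus $\delta\eta\gamma^j\tK^p=\eta\gamma^{j'}\tK^p$ for a $D^{\mathrm{op}}$-linear self-quasi-isogeny $\delta$ of $A_{x_0}$.

The closure of $x_0$ meets $Z$, so $\delta\in L^\times$ by Lemma~\ref{rigid}. Hence $\gamma^{j-j'}\in L^\times\tK^p$ away from $p$. The powers of $\gamma$ are then bounded at $\fq$ modulo the centre, and therefore bounded in $G(F_\fq)$. This contradicts the choice of $\gamma$.
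\end{proof}

\subsection{Two Real Places}
\begin{lemma}\label{lemma-c}
Statement~\eqref{goal} holds in case {\rm(C)}.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the smooth projective surface where $w_\tau,w_{\tau'}\in\{1,s_0\}$ and the other $w_\sigma$ are trivial. It contains the smooth curves $C=\{w_{\tau'}=1\}$ and $C'=C_{\tau',0}=\{w_\tau=1\}$.

The divisor $B$ of the section $h_\tau$ on $\Sigma$ has support $C'$. By~\eqref{class} and Lemma~\ref{zero}, it has degree zero on each component of $C'$. These components are disjoint, so each of them has self-intersection zero.

\emph{Step 1: every regular function on $\Sigma\setminus C'$ is locally constant.} Suppose that $\psi$ is such a function and is nonconstant on a component $\Sigma_0$ of $\Sigma$. Its polar divisor is supported on $C'$, and so has degree zero on each component of $C'$. In particular, it has self-intersection zero, and is disjoint from the divisor of zeros. Thus $\psi$ is a morphism $\Sigma_0\to\PP^1$, constant on each component of $C'\cap\Sigma_0$.

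The morphism $\Fr_{\tau'}$ maps $\Sigma$ onto itself and does not change the chain $H_{\tau,i}$. So $\Fr_{\tau'}^*B=B$. Hence $\Fr_{\tau'}^*$ acts on each finite-dimensional space $H^0(\Sigma,\cO(jB))$ by an injective $k$-linear map, which has finite order. It follows that a power of $\Fr_{\tau'}$ preserves $\Sigma_0$ and $\psi$.

Let $R$ be the normalization of an irreducible component of the geometric generic fibre of $\psi$. Some power $\Fr_{\tau'}^m$, $m\ge1$, induces a map $\theta\colon R\to R$. The curve $R$ avoids $C'$, so $w_\sigma$ is constant on $R$ for all $\sigma\ne\tau'$. By Lemmas~\ref{zero} and~\ref{ample}, the class $\omega'=\sum_i\omega_{\tau',i}$ has positive degree on $R$. Since $\Fr_{\tau'}^*\omega'=p\omega'$, the map $\theta$ has degree $p^m$. It is generically injective, hence purely inseparable.

The graph of $\theta^j$ is therefore transversal to the diagonal. By the Castelnuovo--Severi inequality~\cite[Exercises~V.1.9--10]{Har}, $\theta^j$ has at least $1+p^{mj}-2g(R)p^{mj/2}$ fixed points. So $\theta$ has infinitely many periodic points. Only finitely many points of $R$ lie over $C$. We thus find a geometric point $x$ of $\Sigma_0\setminus(C\cup C')$, lying over the generic point of $\PP^1$, with $\Fr_{\tau'}^e(x)=x$ for some $e\ge1$.

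The last equality gives a $D^{\mathrm{op}}$-linear self-quasi-isogeny $\delta$ of $A_x$. It acts on $H_{\tau',x}$ as an isogeny whose kernel is that of the $e$-th Frobenius. The closure of $x$ maps onto $\PP^1$, so it meets $\psi^{-1}(\infty)\subset C'$. By Lemma~\ref{rigid}, $\delta\in L$. So this Frobenius kernel equals $H_{\tau',x}[p^c]$ for some $c>0$, and $H_{\tau',x}$ is connected. This is impossible, as $w_{\tau'}(x)=s_0$ and $a_{\tau'}=1$.

\emph{Step 2.} The preimage of $C'$ in $W|_\Sigma$ is $Z_1\sqcup Z_2$, where $Z_1$ is the identity section. Suppose that a component $V$ of $W|_\Sigma$ meets both parts, and put $B_i=Z_i\cap V$. These are nonzero effective divisors with $B_1^2=B_2^2=B_1B_2=0$. Let $d_i$ be their degrees with respect to an ample class. By the Hodge index theorem, $d_2B_1-d_1B_2$ is numerically trivial.

A multiple of this divisor is then the divisor of a nonconstant function $\varphi$ on $V$. The characteristic polynomial of $\varphi$ for the cover $V\to\Sigma$ has coefficients that are regular outside $C'$. They are constant by Step~1. So $\varphi$ is constant, a contradiction.

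Every component of $\Sigma$ meets $Z\subset C'$. Hence the components of $W|_\Sigma$ that meet $Z_1$ form a section over $\Sigma$ extending $Z_1$. Restrict it to $C$.
\end{proof}

\subsection{Return to Characteristic Zero}
Let $\mathcal P$ be the set of places of $F$ above the good primes that do not divide $|Q|$ and do not lie below $S$. For $\fp\in\mathcal P$ above $p$, identify $G(F_\fp)$ with $\SL_n(\Q_p)$ and $K_\fp$ with $K=\SL_n(\Z_p)$. Put $\Lambda=\Gamma_{\infty\cup\{\fp\}}$. It is a dense subgroup of $\SL_n(\Q_p)$, and $\Delta=\Lambda\cap K$.

\begin{proposition}\label{two-vertices}
Let $\fp\in\mathcal P$. There are a maximal parahoric subgroup $K'\ne K$ containing the standard Iwahori subgroup, and a homomorphism $\rho'\colon\Lambda\cap K'\to Q$ that coincides with $\rho$ on $\Delta_I$.
\end{proposition}
\begin{proof}
Choose the identification with $\CC$ so that $\tau$ corresponds to $\fp$. By Lemmas~\ref{lemma-a}, \ref{lemma-b} and~\ref{lemma-c}, the cover $W$ has a section over $Y^{\le1}$. By Proposition~\ref{lefschetz} it has a section over $Y$.

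By (E1), the torsor $\Fr_\tau^*(P|_X)$ lifts to a torsor $P'$ on $\cX$. The section of $W$ is an isomorphism $\pi^*P\cong\pi'^*P'$ over $Y$. By (E1) again, it lifts to $\cY$.

Restrict this isomorphism to $\Delta_I\backslash\fD$. There $\pi'$ is the projection onto $(\Lambda\cap K')\backslash\fD$, where $K'$ is the stabilizer of the lattice of index $-a$ in the standard chain. Since $0<a<n$, we have $K'\ne K$. The monodromy of $P'$ on this component, suitably conjugated, is the required $\rho'$.
\end{proof}

\section{Inverting Primes}

\subsection{One Prime}
\begin{lemma}\label{independent}
Let $\Theta$ be a dense subgroup of a finite product $U$ of copies of $\SL_n(\Z_p)$. Let $\alpha$ be a homomorphism from $\Theta$ to a finite group of order prime to $p$. Then $\alpha(\Theta\cap U')=\alpha(\Theta)$ for every open subgroup $U'\le U$. Two such homomorphisms that agree on $\Theta\cap U'$ are equal.
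\end{lemma}
\begin{proof}
We may assume that $U'$ is normal. Then $\alpha(\Theta)/\alpha(\Theta\cap U')$ is a quotient of $U/U'$, which is generated by elements of $p$-power order. So it is trivial. For the last claim, apply this to the pair of homomorphisms.
\end{proof}

\begin{lemma}\label{one-prime}
For $\fp\in\mathcal P$, the homomorphism $\rho|_\Delta$ extends to $\Lambda=\Gamma_{\infty\cup\{\fp\}}$.
\end{lemma}
\begin{proof}
Let $I\le K\cap K'$ be the standard Iwahori subgroup and $\Delta'=\Lambda\cap K'$. The group $\Delta_I$ is cut out of $\Lambda\cap I$ by open conditions at the other places above $p$. By Lemma~\ref{independent}, $\rho=\rho'$ on all of $\Lambda\cap I$. For $n=2$ we are done, since the action on the tree gives $\Lambda=\Delta*_{\Lambda\cap I}\Delta'$.

Let $n\ge3$. By Lemma~\ref{independent}, $\rho(\Delta)=\rho(\Lambda\cap I)=\rho'(\Delta')$; call this group $Q_0$. Consider the subgroups $\Ker(\rho|_\Delta)\cap U$ for open $U\le I$. Conjugation by $\Delta$ or by $\Delta'$ preserves the filter they generate. These two groups generate $\Lambda$, because $K$ and $K'$ generate $\SL_n(\Q_p)$. So we get a group topology on $\Lambda$ in which $\Delta$ is open and precompact.

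Let $\widetilde\Lambda$ be the completion. By Lemma~\ref{independent}, the closures of $\Delta$ and $\Delta'$ are $Q_0\times K$ and $Q_0\times K'$. The two decompositions agree on the closure $Q_0\times I$ of $\Lambda\cap I$. Thus $\widetilde\Lambda$ is an extension of $\SL_n(\Q_p)$ by $Q_0$. It has continuous sections $s$ over $K$ and $s'$ over $K'$, which centralize $Q_0$ and agree on $I$. Their images generate a central extension $E$ of $\SL_n(\Q_p)$, with finite kernel of order prime to $p$.

Every pro-$p$ subgroup of $\SL_n(\Q_p)$ has a unique continuous lift to $E$. Each maximal unipotent subgroup is an increasing union of pro-$p$ groups. So the elementary matrices have canonical lifts $x_{ij}(t)\in E$, and these satisfy the Steinberg relations. By uniqueness, they agree with $s$ and $s'$ wherever those are defined. Put
\[w_{ij}(t)=x_{ij}(t)x_{ji}(-t^{-1})x_{ij}(t),\qquad h_{ij}(t)=w_{ij}(t)w_{ij}(1)^{-1}.\]
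The symbol $\{t,t'\}=h_{ij}(tt')h_{ij}(t)^{-1}h_{ij}(t')^{-1}$ is independent of $(i,j)$, is bimultiplicative and skew-symmetric, and satisfies $\{-t,t\}=1$. If it is trivial, the $x_{ij}(t)$ define a homomorphic section $\SL_n(\Q_p)\to E$~\cite[\S9]{Mil}.

For $u\in\Z_p^\times$ we have $h_{ij}(u)\in s(K)$. So the symbol is trivial on pairs of units. Since $K'\ne K$, we can choose $(i,j)$ such that $x_{ij}(p\Z_p)$ and $x_{ji}(p^{-1}\Z_p)$ lie in $s'(K')$. Then
\[h_{ij}(up)h_{ij}(p)^{-1}=w_{ij}(up)w_{ij}(p)^{-1}\in s'(K').\]
This element and $h_{ij}(u)\in s(K)$ lift the same diagonal matrix of $I$, so they are equal. Hence $\{p,u\}=1$, and also $\{p,p\}=\{-1,p\}=1$.

The symbol is therefore trivial, and $s$ extends to a section over $\SL_n(\Q_p)$ centralizing $Q_0$. So $\widetilde\Lambda=Q_0\times\SL_n(\Q_p)$, and the projection to $Q_0$ extends $\rho|_\Delta$.
\end{proof}

\subsection{All Primes}
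\begin{proposition}\label{inverting}
The homomorphism $\rho\colon\Gamma_S\to Q$ extends to $\Gamma_{S\cup\mathcal P}$.
\end{proposition}
\begin{proof}
We add the places of $\mathcal P$ one at a time. Suppose that $\rho$ has been extended to $\alpha\colon\Gamma_T\to Q$, and let $\fp\in\mathcal P\setminus T$. Let $\beta\colon\Lambda\to Q$ be given by Lemma~\ref{one-prime}. The two maps agree on $\Gamma_T\cap\Lambda=\Delta$.

For $\gamma\in\Gamma_T$, the group $\Lambda_\gamma=\Lambda\cap\gamma^{-1}\Lambda\gamma$ is dense in $\SL_n(\Q_p)$ by strong approximation. Hence $\Gamma_{T\cup\{\fp\}}=\Lambda_\gamma\Gamma_T$. The elements $x\in\Lambda_\gamma$ with
\[\beta(\gamma x\gamma^{-1})=\alpha(\gamma)\beta(x)\alpha(\gamma)^{-1}\]
form a subgroup of finite index. This subgroup is dense, because $\SL_n(\Q_p)$ has no proper subgroups of finite index. It also contains $\Lambda_\gamma\cap K$. So it is all of $\Lambda_\gamma$.

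Put $\widetilde\alpha(x\gamma)=\beta(x)\alpha(\gamma)$ for $x\in\Lambda$ and $\gamma\in\Gamma_T$. This is a well-defined map on $\Gamma_{T\cup\{\fp\}}$, and $\widetilde\alpha(xy)=\beta(x)\widetilde\alpha(y)$ for $x\in\Lambda$. Given $\gamma\in\Gamma_T$, write $y=x\gamma'$ with $x\in\Lambda_\gamma$ and $\gamma'\in\Gamma_T$. Then
\[\widetilde\alpha(\gamma y)=\beta(\gamma x\gamma^{-1})\alpha(\gamma\gamma')=\alpha(\gamma)\widetilde\alpha(y).\]
Thus $\widetilde\alpha$ is a homomorphism extending $\alpha$.
\end{proof}

\section{Proof of the Main Results}

\subsection{Triviality of the Congruence Kernel}
\begin{theorem}\label{main}
Let $F$ be a totally real field, $L/F$ a totally imaginary quadratic extension, and $D$ a central simple $L$-algebra of degree $n\ge2$ with an involution $\dagger$ inducing complex conjugation. Suppose that $G=\SU(D,\dagger)$ is anisotropic and that $G(F\otimes\R)$ is noncompact. Let $S$ be a finite admissible set with $\mathrm{rk}_S\,G\ge2$.

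Then $C^S(G)=1$. In other words, every $S$-arithmetic subgroup of $G(F)$ is a congruence subgroup.
\end{theorem}
\begin{proof}
Let $\rho\colon\Gamma_S\to Q$ be a homomorphism to a finite group. By Proposition~\ref{inverting} it extends to $\Gamma_T$, where $T=S\cup\mathcal P$. This set satisfies the hypotheses of Proposition~\ref{large}. So the extension is trivial on $\Gamma_T\cap U$ for an open subgroup $U\le\prod_{v\notin T}K_v$. Hence $\Ker\rho$ contains the congruence subgroup $\Gamma_S\cap U$.
\end{proof}

\subsection{The Standard Classification}
Let $\cO_S$ be the ring of $S$-integers of $F$. For a group scheme $\cG$ over a ring $R$ and an ideal $I$, write $\cG(R,I)$ for the kernel of reduction modulo $I$. Write $\mathrm C(R,I)$ for the preimage of the centre of $\cG(R/I)$. No integer is assumed invertible in the next theorem.

\begin{theorem}
In the situation of Theorem~\ref{main}, let $n\ge4$, and let $\cG$ be a semisimple group scheme over $\cO_S$ with generic fibre $G$. A subgroup $H\le\cG(\cO_S)$ is normal if and only if
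\[\cG(\cO_S,I)\le H\le\mathrm C(\cO_S,I)\]
for some ideal $I$ of $\cO_S$. This ideal is unique.
\end{theorem}
\begin{proof}
First let $R$ be a finite quotient of $\cO_S$. Over $R$ the group $\cG$ is quasi-split of isotropic rank at least $2$, and its structure constants are $\pm1$. By~\cite[Theorem~1.1]{SS}, the relative elementary groups satisfy $\mathrm E(R,I)=[\cG(R,I),\mathrm E(R)]$. By the same theorem, each normal subgroup of $\cG(R)$ lies between $\mathrm E(R,I)$ and $\mathrm C(R,I)$ for a unique $I$.

We claim that $\mathrm E(R,I)=\cG(R,I)$. We may assume that $R$ is local, with maximal ideal $\fm$ and residue field $\kappa$. The group $\cG(\kappa)=\mathrm E(\kappa)$ is $\SL_n(\kappa)$ or $\SU_n(\kappa)$. It is perfect and irreducible on $\overline\kappa^{\,n}$. So it has no nonzero invariants in $\mathfrak{gl}_n(\overline\kappa)/\overline\kappa$, and dually no nonzero coinvariants in $\mathfrak g=\Lie\cG_\kappa$. For $I\subset\fm$ we have $\cG(R,I)/\cG(R,\fm I)\cong\mathfrak g\otimes I/\fm I$. Hence $\cG(R,I)=\mathrm E(R,I)\,\cG(R,\fm I)$, and the claim follows by induction. The case $I=R$ follows from the case $I=\fm$.

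Now let $H$ be normal in $\cG(\cO_S)$. If $H$ is central, take $I=0$. Otherwise $H$ has finite index by Margulis's theorem~\cite[Chapter~VIII]{Mar}. By Theorem~\ref{main}, it contains $\cG(\cO_S,J)$ for some $J\ne0$. Reduction modulo $J$ is surjective by strong approximation, so the case $R=\cO_S/J$ gives the ideal $I$.

Two nonzero ideals $I,I'$ with this property coincide, by uniqueness over $\cO_S/II'$. The zero ideal occurs exactly when $H$ is finite. Conversely, any subgroup between $\cG(\cO_S,I)$ and $\mathrm C(\cO_S,I)$ is normal, being central modulo $\cG(\cO_S,I)$.
\end{proof}

\end{document}
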